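\documentclass[12pt,a4paper,reqno,oneside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\W}{\mathbb W}
\newcommand{\LL}{\mathbb L}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\pr}{\mathsf p}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inter}{int}

\begin{document}

\title[Regularization by Noise of Conservation Laws]{$C^{1-}$-Regularization by Noise of Systems of Conservation Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

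\begin{abstract}
We show that one fixed divergence-free transport noise removes the shocks from every system of conservation laws on a torus of dimension $d\ge2$. No viscosity is added. The noise is a superposition of Kraichnan fields whose H\"older exponents tend to zero. For every locally Lipschitz flux and every measurable initial datum with values in a compact set of admissible states, the perturbed system has a unique maximal weak solution, without any entropy condition. At positive times this solution is H\"older continuous of every order less than one, and it can cease to exist only by leaving every compact set of states. For the compressible Euler equations it is global with probability close to one if the noise is strong, or if the datum is close to a constant. For scalar laws and for the relativistic Euler equations it is global almost surely, for all bounded data and arbitrarily weak noise.
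\end{abstract}

\maketitle

\section{Introduction}

Consider, on the torus $\T^d$ with $d\ge2$, the system of $n$ conservation laws
\begin{equation}\label{CL}
\partial_tU+\dv F(U)=0,\qquad U|_{t=0}=U_0,
\end{equation}
whose flux $F=(F_1,\dots,F_d)$ is defined on an open convex set $\OO\subset\R^n$ of admissible states.

If $F$ and $U_0$ are smooth and the system is symmetrizable, then \eqref{CL} has a smooth solution for a short time \cite{Daf}. In general this solution breaks down, typically through a shock, and one is left with weak solutions. For $n=1$ the entropy condition selects exactly one of them \cite{Kru}. For systems in several dimensions it does not: the isentropic Euler equations can have infinitely many bounded entropy solutions, even for Lipschitz data \cite{DLS,CDK}. No well-posedness theory for general bounded data is available.

Our purpose is to restore well-posedness, and to suppress the shocks, by letting a random incompressible velocity field stir the conserved quantities. We study the Stratonovich equation
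\begin{equation}\label{SCL}
dU+\dv F(U)\,dt+\mu\,(\circ\, d\W_t\cdot\nabla)U=0,\qquad U|_{t=0}=U_0,
\end{equation}
where $\mu\ne0$ is the intensity of the noise and
\begin{equation}\label{series}
\W_t(x)=\sum_{l\ge1}\lambda_l\,\W^{\alpha_l}_t(x).
\end{equation}
The $\W^{\alpha_l}$ are independent divergence-free Kraichnan fields, Brownian in time and of spatial regularity $\alpha_l\in(0,\frac12)$. We assume that $\alpha_l$ decreases strictly to $0$, that $\lambda_l\neq0$, and that $\sum_l\lambda_l^2<\infty$. The noise is linear and local. It preserves $\int U\,dx$, and formally it preserves every integral $\int\Psi(U)\,dx$.

The form of \eqref{series} is suggested by the work of Amine, Ba\~nos and Proske \cite{ABP}. They showed that a series of fractional Brownian motions with Hurst parameters tending to zero gives a singular ordinary differential equation a smooth flow, and they proposed that a principle of this kind should apply to conservation laws and to fluids. Their noise is constant in space. Inserted in \eqref{SCL}, such a noise merely translates the solution of \eqref{CL}, shocks included. We therefore move their construction from the time variable to the space variable.

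Let $F$ be locally Lipschitz, and let $U_0$ be measurable with values in a compact subset of $\OO$. We prove the following.
\begin{itemize}
\item[(A)] Equation \eqref{SCL} has a unique maximal weak solution $(U,\tau)$. No entropy condition is needed. Almost surely $\tau>0$ and
\[
U\in C\big((0,\tau);C^\beta(\T^d)\big)\qquad\text{for every }\beta<1 .
\]
If $\tau<\infty$, then $U$ leaves every compact subset of $\OO$ (Theorem \ref{local}).
\item[(B)] For large $|\mu|$ we have $\PP(\tau<\infty)\le C\mu^{-4}$. For every $\mu\ne0$, the probability $\PP(\tau<\infty)$ tends to zero as $U_0$ tends uniformly to a constant state at which the system is symmetrizable (Theorem \ref{whp}).
\item[(C)] If $F$ is Lipschitz on a closed convex set that is invariant under the Lax--Friedrichs scheme, then the solution is global almost surely, for all bounded data in that set and all $\mu\ne0$ (Theorem \ref{global}).
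\end{itemize}
Thus initial discontinuities disappear at once, and no shock ever forms.

Statements (A) and (B) apply to the Euler equations of a polytropic gas in two and three dimensions, including discontinuous data (Corollary \ref{euler}). For these equations the only remaining causes of breakdown are that the density or the pressure reaches zero, or that the solution becomes unbounded. We do not exclude these events when the data are large and the noise is weak. Statement (C) applies to all scalar laws and to the relativistic Euler equations, vacuum included (Corollary \ref{relativistic}).

\bigskip

Let us compare this with earlier work. For ordinary differential equations, the effect found in \cite{ABP} was explained pathwise and extended to distributional drifts by Harang and Perkowski \cite{HP} and by Galeati and Gubinelli \cite{GG}, building on \cite{CG}. For linear transport equations, well-posedness by noise goes back to Flandoli, Gubinelli and Priola \cite{FGP}. For scalar conservation laws, noise can compensate for an irregular dependence of the flux on $x$ \cite{GM}, and a random modulation of the flux has a regularizing effect on entropy solutions \cite{GS,ChG}. However, shocks still form in the Burgers equation with constant or smooth transport noise \cite{Fl,ABT}.

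For the compressible Euler equations, non-uniqueness persists under additive and multiplicative forcing \cite{BFH,CFF}. Transport noise acting on density and momentum as in \eqref{SCL} was studied for viscous gases in \cite{BFHZ}; see also \cite{KTW} for pseudo-differential noise. Blow-up in fluid equations can be prevented by a superlinear It\^o noise that depends on a high norm of the solution \cite{BMX}, but such a noise is not conservative. For incompressible viscous fluids, Flandoli and Luo \cite{FL} and Agresti \cite{Ag} obtained global solutions with high probability by means of a strong transport noise at high frequencies; see also \cite{JR}. To our knowledge, no transport noise was known to prevent shocks, or to restore uniqueness of weak solutions, for multidimensional systems of conservation laws.

The closest results concern Kraichnan noise \cite{Kr,LR}. Coghi and Maurelli \cite{CM} discovered that it produces a coercive term in negative Sobolev norms, and used this to prove uniqueness for the two-dimensional incompressible Euler equations. The effect was quantified by Galeati, Grotto and Maurelli \cite{GGM}, and applied to active scalars by Bagnara, Galeati and Maurelli \cite{BGM}. Our uniqueness proof (Proposition \ref{L2}) adapts their idea.

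\bigskip

The method rests on two principles.

\medskip
\textbf{1.} \emph{Eddy diffusion at every scale.} Fix a frequency $R$. The modes of $\W$ above $R$ act on the lower frequencies of the solution like a viscosity $\kappa(R)$. This is the mechanism of the scaling limits in \cite{Ga,FL}. The modes below $R$ mainly sweep the solution along, which changes no $L^p$ norm, and they deform it at a rate $s(R)$. For the noise \eqref{series} we have $s(R)=o(R^2\kappa(R))$, and $\kappa(R)$ decays more slowly than any power of $R$. The diffusion therefore dominates both the deformation and the first order term $\dv F(U)$.

\medskip
\textbf{2.} \emph{Pointwise control from high moments.} The Euler flux makes sense only while the solution stays in $\OO$. This calls for pointwise bounds, which second moments do not provide. Our main estimate (Proposition \ref{Lp}) shows that the linear equation maps a flux in $L^p$ to a solution with almost one derivative in $L^p$, for every large $p$. It is a rigorous counterpart of the perturbative prediction of Gaw\c edzki and Kupiainen \cite{GK} that intermittency becomes weak as $\alpha\to0$.

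\bigskip

Section \ref{frame} fixes the setting. Section \ref{noise} introduces the class of noises and proves the linear estimates. Section \ref{construction} constructs the solution and proves (A). Section \ref{globalsec} proves (B) and (C) and treats the Euler equations. The appendix contains three elementary lemmas.

\subsection{Notation}
The torus $\T^d=\R^d/2\pi\Z^d$ carries normalized Lebesgue measure, $\|\cdot\|_p$ is the norm of $L^p(\T^d)$, and $\Z^d_0=\Z^d\setminus\{0\}$. Vectors and matrices carry the Euclidean norm. The letters $c,C$ denote positive constants that may change from line to line. The letters $M,N$ in sums denote dyadic numbers $1,2,4,\dots$

\section{Framework and Setting}\label{frame}

\subsection{Fourier series and dyadic blocks}
We write $\hat f(\xi)$ for the Fourier coefficients of $f$, and
\[
\bar f=\hat f(0),\qquad |f|_a^2=\sum_{\xi\ne0}|\xi|^{2a}|\hat f(\xi)|^2,\qquad \|f\|_{H^a}^2=|\bar f|^2+|f|_a^2 .
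\]
In particular $|f|_0=\|f-\bar f\|_2$.

Fix a smooth radial function $\chi$ on $\R^d$, equal to $1$ on $\{|\xi|\le\frac12\}$ and supported in $\{|\xi|<1\}$. Let $\Delta_N$ be the Fourier multiplier $\chi(\xi/2N)-\chi(\xi/N)$. Then $f=\bar f+\sum_N\Delta_Nf$. Moreover $\Delta_Nf=\phi_N*f$, where $\phi_N=N^d\phi(N\cdot)$ for a real Schwartz function $\phi$ and the convolution is over $\R^d$. We use the Besov norms
\[
\|f\|_{B^\theta_p}^p=|\bar f|^p+\sum_NN^{\theta p}\|\Delta_Nf\|_p^p .
\]
Recall that $\|\Delta_Nf\|_p\le C\|f\|_p$ and $\|\nabla\Delta_Nf\|_p\le CN\|\Delta_Nf\|_p$. For $0<\theta<1$ the space $B^\theta_p$ embeds in $L^p$, and it embeds compactly in $C^\beta$ if $0<\beta<\theta-d/p$; see \cite{BCD}.

\subsection{Transport noise}
Let $(c_k)_{k\in\Z^d_0}$ be a square summable family of nonnegative numbers that depend only on $|k|$. Let $\Pi_k$ be the orthogonal projection onto $k^\perp$. Choose one vector $k$ from each pair $\{k,-k\}$, and an orthonormal basis $e_{k,1},\dots,e_{k,d-1}$ of $k^\perp$. Enumerate the divergence-free fields
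\[
\sqrt2\,c_ke_{k,i}\cos(k\cdot x),\qquad \sqrt2\,c_ke_{k,i}\sin(k\cdot x)
\]
as $(\sigma_j)_{j\ge1}$, and let $k_j$ be the wave vector of $\sigma_j$. The noise is
\[
\W_t(x)=\sum_j\sigma_j(x)W^j_t,
\]
where the $W^j$ are independent Brownian motions for a filtration satisfying the usual conditions. Put
\[
\kappa(R)=\frac{d-1}{2d}\sum_{|k|>R}c_k^2,\qquad \kappa=\kappa(0),\qquad s(R)=\sum_{|k|\le R}c_k^2|k|^2 .
\]
By the symmetries of the lattice,
\begin{equation}\label{iso}
\sum_{|k|>R}c_k^2\,\Pi_k=2\kappa(R)I .
\end{equation}
For every $R\le\infty$ we have
\begin{equation}\label{cov}
\sum_{|k_j|\le R}\sigma_j(x)\otimes\sigma_j(y)=\mathcal C_R(x-y),\qquad \mathcal C_R(h):=\sum_{|k|\le R}c_k^2\,\Pi_k\cos(k\cdot h).
\end{equation}

\subsection{Solutions}
The time change $t\mapsto t/\mu^2$ transforms \eqref{SCL} into the same equation with intensity $1$ and flux $\mu^{-2}F$. We therefore take $\mu=1$, except where $\mu$ appears explicitly.

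Since $\sigma_j\cdot\nabla\sigma_j=0$, the It\^o--Stratonovich corrector is $\frac12\sum_j(\sigma_j\cdot\nabla)^2=\kappa\Delta$. As is customary for rough noise \cite{LR,GGM}, the It\^o form serves as the definition. We first consider the linear equation
\begin{equation}\label{L}
dZ=(\kappa\Delta Z+g+\dv G)\,dt-\sum_j\sigma_j\cdot\nabla Z\,dW^j .
\end{equation}
Initial data are deterministic. We write $\LL^p$ for the space of progressively measurable processes with $\E\int_0^T\|\cdot\|_p^p\,dt<\infty$ for all $T$.

\begin{defn}
Let $\tau$ be a bounded stopping time and $Z_0\in L^2$. Let $Z,g,G$ be progressively measurable and square integrable in $(\omega,t,x)$ on $\{t\le\tau\}$. We say that $Z$ \emph{solves \eqref{L} on $[0,\tau]$} if, for every trigonometric polynomial $\zeta$, almost surely for all $t\le\tau$,
\begin{align*}
\langle Z_t,\zeta\rangle=\langle Z_0,\zeta\rangle&+\int_0^t\big(\kappa\langle Z,\Delta\zeta\rangle+\langle g,\zeta\rangle-\langle G,\nabla\zeta\rangle\big)\,dr\\
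&+\sum_j\int_0^t\langle Z,\sigma_j\cdot\nabla\zeta\rangle\,dW^j .
\end{align*}
A solution is \emph{global} if this holds on $[0,T]$ for every $T$.
\end{defn}

The series converges because
\begin{equation}\label{tail}
\sum_{|k_j|>R}|\langle Z,\sigma_j\cdot\nabla\zeta\rangle|^2\le2\kappa(R)\|Z\|_2^2\|\nabla\zeta\|_2^2 .
\end{equation}
The Fourier coefficients of a solution are continuous semimartingales. At the null set of times at which $Z_t$ is not yet known to be a function, it is understood as a formal Fourier series, and its norms may be infinite.

\begin{defn}
A pair $(U,\tau)$ is a \emph{local solution} of \eqref{SCL} if there are bounded stopping times $\tau_l\uparrow\tau$ and compact sets $K_l\subset\OO$ with the following property. On $[0,\tau_l]$ the process $U$ takes values in $K_l$ almost everywhere, and it solves \eqref{L} with datum $U_0$, $g=0$ and $G=-F(U)$.
\end{defn}

The filtration may be larger than that of the noise, and no entropy inequality is required.

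\section{A Regularizing Transport Noise}\label{noise}

We call $\W$ \emph{regularizing} if $\kappa(R)>0$ for all $R$ and
\begin{equation}\label{H}
\varpi(R):=\frac{s(R)}{R^2\kappa(R)}\longrightarrow0\qquad\text{as }R\to\infty .
\end{equation}
The Kraichnan field $\W^\alpha$ is normalized by $c_k^2=\alpha|k|^{-d-2\alpha}$. Thus \eqref{series} is the noise with
\[
c_k^2=\sum_{l\ge1}\lambda_l^2\,\alpha_l\,|k|^{-d-2\alpha_l}.
\]

\begin{thm}\label{example}
The noise \eqref{series} is regularizing. For every regularizing noise and every $\varepsilon>0$ there is $c>0$ such that
\begin{equation}\label{slow}
\kappa(R)\ge cR^{-\varepsilon},\qquad R\ge1 .
\end{equation}
\end{thm}

\begin{proof}
Comparison with integrals gives, uniformly in $R\ge1$ and $\alpha\in(0,\frac12)$,
\[
cR^{-2\alpha}\le\alpha\sum_{|k|>R}|k|^{-d-2\alpha}\le CR^{-2\alpha},\qquad \sum_{0<|k|\le R}|k|^{2-d-2\alpha}\le CR^{2-2\alpha}.
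\]
Hence $\sum c_k^2<\infty$ and
\[
\varpi(R)\le C\,\frac{\sum_l\lambda_l^2\alpha_lR^{-2\alpha_l}}{\sum_l\lambda_l^2R^{-2\alpha_l}} .
\]
Fix $l_0$. The terms with $l<l_0$ in the numerator are $o(R^{-2\alpha_{l_0}})$, so $\limsup\varpi\le C\alpha_{l_0}$. Letting $l_0\to\infty$ gives \eqref{H}.

For any noise with $\kappa(R)>0$ for all $R$,
\[
\kappa(R)-\kappa(2R)\le\frac{s(2R)}{2R^2}=2\varpi(2R)\,\kappa(2R).
\]
Under \eqref{H} we get $\kappa(2R)\ge2^{-\varepsilon}\kappa(R)$ for large $R$, and \eqref{slow} follows.
\end{proof}

Another example is $c_k^2=|k|^{-d}(\log(2+|k|))^{-1-a}$ with $a>0$. \emph{From now on $\W$ is any regularizing noise}, and constants may depend on it and on $d$ and $n$.

The first estimate concerns second moments. It holds for every solution, and it will give uniqueness.

\begin{prop}\label{L2}
There are $c_0>0$ and a weight $\varphi$ on $\Z_0^d$ with $c|\xi|^{-1}\le\varphi(\xi)\le|\xi|^{-1}$ for which the following holds. Put
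\[
(f,h)_*=\operatorname{Re}\sum_{\xi\ne0}\varphi(\xi)\,\hat f(\xi)\cdot\overline{\hat h(\xi)},\qquad |f|_*^2=(f,f)_* .
\]
If $Z$ solves \eqref{L} on $[0,\tau]$ with $g=0$, then $\bar Z$ is constant in time and
\begin{equation}\label{L2est}
\E|Z_\tau|_*^2+c_0\,\E\int_0^\tau|Z|_{1/4}^2\,dt\le|Z_0|_*^2+2\,\E\int_0^\tau(Z,\dv G)_*\,dt .
\end{equation}
Moreover $|(Z,\dv G)_*|\le|Z|_0\|G\|_2$.
\end{prop}

\begin{proof}
The statement about $\bar Z$ follows by taking $\zeta$ constant, and the last bound follows from $|\xi|\varphi(\xi)\le1$. For distinct $\xi,\eta\in\Z_0^d$ let
\begin{equation}\label{rates}
q(\xi,\eta)=c_{\xi-\eta}^2\,|\Pi_{\xi-\eta}\xi|^2,\qquad \mathcal Lf(\xi)=\sum_{\eta}q(\xi,\eta)\big(f(\eta)-f(\xi)\big).
\end{equation}
Since $\Pi_{\xi-\eta}\xi=\Pi_{\xi-\eta}\eta$, the kernel $q$ is symmetric. By \eqref{iso} and $\Pi_\xi\xi=0$ we have $\sum_\eta q(\xi,\eta)=2\kappa|\xi|^2$. Pairing each cosine with the corresponding sine gives
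\[
\sum_j\big|\widehat{\sigma_j\cdot\nabla Z}(\xi)\big|^2=\sum_\eta q(\xi,\eta)|\hat Z(\eta)|^2 .
\]

Apply It\^o's formula to $|\hat Z(\xi)|^2$. The equation and \eqref{tail} give $\E\sup_{t\le\tau}|\hat Z_t(\xi)|^2<\infty$, so the stochastic integral has mean zero. With $A(\xi)=\E\int_0^\tau|\hat Z(\xi)|^2dt$ we obtain
\begin{equation}\label{master}
\E|\hat Z_\tau(\xi)|^2=|\hat Z_0(\xi)|^2+\mathcal LA(\xi)+2\operatorname{Re}\E\int_0^\tau\hat Z(\xi)\cdot\overline{\widehat{\dv G}(\xi)}\,dt .
\end{equation}
Note that $A$ is summable.

Lemma \ref{weights} provides $R_0$ such that the weights $\varphi_a(\xi)=\max(|\xi|,R_0)^{-a}$, $a=1,2$, satisfy $\mathcal L\varphi_a\le-c|\xi|^{3/2}\varphi_a$. Put $\varphi=\varphi_1$ and $\psi_R=\min(\varphi_1,R\varphi_2)$. At each point $\xi$, the function $\psi_R$ touches one of $\varphi_1$, $R\varphi_2$ from below. Since $q\ge0$, it follows that
\[
\mathcal L\psi_R\le-c|\xi|^{3/2}\psi_R .
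\]
We also have $|\xi|^2\psi_R\le R$, so $\sum_{\xi,\eta}q(\xi,\eta)\psi_R(\xi)A(\xi)<\infty$. By Tonelli's theorem and the symmetry of $q$,
\[
\sum_\xi\psi_R\,\mathcal LA=\sum_\xi A\,\mathcal L\psi_R\le-c\sum_\xi|\xi|^{3/2}\psi_RA .
\]
Multiply \eqref{master} by $\psi_R(\xi)$, sum over $\xi$, and let $R\to\infty$. The source term converges by dominated convergence, and the other terms by monotone convergence. This gives \eqref{L2est}.
\end{proof}

The second estimate is the main one. For $m\in\mathbb N\cup\{\infty\}$, let $(\ref{L})_m$ denote equation \eqref{L} with the sum restricted to $|k_j|\le m$ and with the term $\kappa\Delta Z$ unchanged.

\begin{prop}\label{Lp}
Let $p\ge4$ and $\frac12<\theta<1$. Let $Z$ be a global solution of $(\ref{L})_m$ with $Z_0=0$ and $g,G\in\LL^p$. Assume that $\E\int_0^T\|Z\|^p_{B^\theta_p}dt<\infty$ for all $T$. Then, for every bounded stopping time $\tau$,
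\begin{equation}\label{Lpest}
\E\|Z_\tau\|^p_{B^{\theta-2/p}_p}+\E\int_0^\tau\|Z\|^p_{B^\theta_p}\,dt\le C\,\E\int_0^\tau\big(\|Z\|_p^p+\|g\|_p^p+\|G\|_p^p\big)\,dt,
\end{equation}
where $C$ is independent of $m$ and $\tau$.
\end{prop}

\begin{proof}
The equation acts componentwise, so we may assume that $Z$ is scalar. Put
\[
Z_N=\Delta_NZ,\qquad z_N=\|Z_N\|_p,\qquad y=\|g\|_p+\|G\|_p .
\]
The block $Z_N$ is a finite-dimensional semimartingale. By It\^o's formula and an integration by parts, $z_N^p$ is a local martingale plus a drift that is at most
\begin{equation}\label{drift}
\frac{p(p-1)}2\int_{\T^d}|Z_N|^{p-2}\big(Q_N-2\kappa|\nabla Z_N|^2\big)\,dx+CNz_N^{p-1}y,
\end{equation}
where
\[
Q_N=\sum_{j\ge1}|\Delta_N\dv(\sigma_jZ)|^2 .
\]
Here we have included the indices with $|k_j|>m$, which only increases $Q_N$. Let $\Lambda\ge4$ be a dyadic number, to be chosen later, and let $R=\Lambda N$. Split $Q_N=Q_N'+Q_N''$ according to whether $|k_j|\le R$ or $|k_j|>R$. Until $\Lambda$ is chosen, all constants are independent of it.

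\smallskip
\emph{Low modes.} Write $\delta_hZ(x)=Z(x-h)-Z(x)$. Since $\dv\sigma_j=0$,
\[
\Delta_N\dv(\sigma_jZ)(x)=\int_{\R^d}\nabla\phi_N(h)\cdot\sigma_j(x-h)\,\delta_hZ(x)\,dh .
\]
Hence, by \eqref{cov},
\[
Q_N'=\iint\nabla\phi_N(h)\cdot\mathcal C_R(h-h')\nabla\phi_N(h')\;\delta_hZ\,\delta_{h'}Z\,dh\,dh' .
\]
We have $\mathcal C_R(0)=2(\kappa-\kappa(R))I$ and $\int\nabla\phi_N(h)\,\delta_hZ\,dh=\nabla Z_N$. In operator norm,
\begin{align*}
\|\mathcal C_R(h-h')-\mathcal C_R(0)\|&\le\tfrac12s(R)|h-h'|^2\\
&\le s(R)N^{-2}(1+N^2|h|^2)(1+N^2|h'|^2).
\end{align*}
Therefore
\[
Q_N'\le2(\kappa-\kappa(R))|\nabla Z_N|^2+s(R)J_N^2,
\]
where
\[
J_N=\frac1N\int_{\R^d}|\nabla\phi_N(h)|\,(1+N^2|h|^2)\,|\delta_hZ|\,dh .
\]
Put $b_N=\sum_M\min(1,M/N)\,z_M$. Then
\[
\|\delta_hZ\|_p\le C\sum_M\min(1,M|h|)\,z_M\le C(1+N|h|)\,b_N .
\]
Since $\phi$ is a Schwartz function, $\|J_N\|_p\le Cb_N$.

\smallskip
\emph{High modes.} If $|k_j|>R$, then $\Delta_N\dv(\sigma_jZ)$ involves only frequencies of $Z$ of modulus at least $R-2N\ge R/2$. We may thus replace $Z$ by $Z^>=\sum_{M\ge R/4}Z_M$ in $Q_N''$. By \eqref{iso}, the matrices $\mathcal C_\infty(h)-\mathcal C_R(h)$ have operator norm at most $2\kappa(R)$. Hence
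\[
Q_N''\le2\kappa(R)\big(|\nabla\phi_N|*|Z^>|\big)^2 .
\]
With $r_N=\sum_{M\ge R/4}z_M$ this gives $\|Q_N''\|_{p/2}\le C\kappa(R)N^2r_N^2$.

\smallskip
\emph{One block.} Insert both bounds in \eqref{drift}. The terms $2\kappa|\nabla Z_N|^2$ cancel, and $-2\kappa(R)|\nabla Z_N|^2$ remains. By Lemma \ref{bernstein} and H\"older's inequality, the drift of $z_N^p$ is at most
\[
\kappa(R)N^2\Big(-cz_N^p+Cz_N^{p-2}\big(\Lambda^2\varpi(R)\,b_N^2+r_N^2\big)+Cz_N^{p-1}\frac{y}{N\kappa(R)}\Big).
\]
Apply Young's inequality, and remove the local martingale by localization and Fatou's lemma. Since $\kappa(R)\le\kappa$, we obtain constants $c_1,C_1$ such that
\begin{multline}\label{block}
\frac{\E z_N(\tau)^p}{\kappa N^2}+c_1\E\int_0^\tau z_N^p\,dt\\
\le C_1\E\int_0^\tau\Big(\big(\Lambda^2\varpi(\Lambda N)\big)^{p/2}b_N^p+r_N^p+\Big(\frac{y}{N\kappa(\Lambda N)}\Big)^p\Big)dt .
\end{multline}

\smallskip
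\emph{Summation.} Let $\mathcal D=\sum_NN^{\theta p}z_N^p$. Since $0<\theta<1$, Young's inequality for convolutions of sequences gives
\[
\sum_NN^{\theta p}b_N^p\le C_2\mathcal D,\qquad \sum_NN^{\theta p}r_N^p\le C_2\Lambda^{-\theta p}\mathcal D .
\]
Choose $\Lambda$ so that $C_1C_2\Lambda^{-\theta p}\le c_1/4$. Then use \eqref{H} to choose $N_0$ so that
\[
C_1C_2\big(\Lambda^2\varpi(\Lambda N)\big)^{p/2}\le c_1/4\qquad\text{for }N\ge N_0 .
\]
For the finitely many $N<N_0$ we use
\[
b_N^p\le\Big(\sum_Mz_M\Big)^p\le\varepsilon\mathcal D+C_\varepsilon\|Z\|_p^p,
\]
with $\varepsilon$ so small that these blocks contribute at most a further $c_1\mathcal D/4$. Finally, $\sum_N(N^{\theta-1}/\kappa(\Lambda N))^p<\infty$ by \eqref{slow}.

Multiply \eqref{block} by $N^{\theta p}$ and sum over $N$. Since $\E\int_0^\tau\mathcal D\,dt$ is finite, the terms containing $\mathcal D$ on the right can be absorbed. This proves \eqref{Lpest} for $Z-\bar Z$. For the mean we have $d\bar Z=\bar g\,dt$, so $|\bar Z_\tau|^p\le C\int_0^\tau(\|Z\|_p^p+\|g\|_p^p)\,dt$.
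\end{proof}

We can now solve the linear equation.

\begin{thm}\label{linear}
Let $p\ge4$, $\frac12<\theta<1$, $Z_0\in L^\infty$ and $g,G\in\LL^p$. Then \eqref{L} has a unique global solution $Z$. It belongs to $\LL^p$ and has the following properties.
\begin{itemize}
\item[(a)] If $Z_0=0$, then \eqref{Lpest} holds, and for $t\le T$
\begin{equation}\label{gron}
\E\|Z_t\|_p^p\le C_T\,\E\int_0^t\big(\|g\|_p^p+\|G\|_p^p\big)\,dr .
\end{equation}
If also $0<\beta<\theta-(d+2)/p$, then $Z\in C([0,\infty);C^\beta)$ almost surely.
\item[(b)] If $Z$ is scalar, $Z_0\ge0$, $g\ge0$ and $G=0$, then $Z\ge0$.
\item[(c)] If $g=0$ and $G=0$, then $Z$ takes values in every closed convex set that contains the values of $Z_0$. Moreover $Z\in C((0,\infty);C^\beta)$ almost surely, for every $\beta<1$.
\end{itemize}
\end{thm}

\begin{proof}
Uniqueness follows from Proposition \ref{L2}. For existence, let $Z^m$ solve $(\ref{L})_m$ with $Z_0,g,G$ replaced by their convolutions in $x$ with the $m$-th Fej\'er kernel. This equation has smooth coefficients, and it is uniformly parabolic because
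\[
2\kappa I-\sum_{|k_j|\le m}\sigma_j\otimes\sigma_j=2\kappa(m)I>0 .
\]
By the classical energy theory \cite{RL}, $Z^m$ exists and $\E\sup_{t\le T}\|Z^m_t\|_{H^a}^p<\infty$ for all $a$ and $T$.

Under the assumptions of (b), apply It\^o's formula to $\int\Psi(Z^m)\,dx$ with $\Psi(z)=\min(z,0)^4$. The stochastic integral vanishes because $\dv\sigma_j=0$. The second order terms add up to $-\kappa(m)\int\Psi''(Z^m)|\nabla Z^m|^2dx\le0$, and the source term is nonpositive. Hence $Z^m\ge0$. Constants solve the homogeneous equation, so $Z^m$ is bounded by $\|Z_0\|_\infty$, componentwise, when $g$ and $G$ vanish.

If instead $Z_0=0$, then Proposition \ref{Lp} applies to $Z^m$. Since $\theta>2/p$, the space $B_p^{\theta-2/p}$ embeds in $L^p$. Gronwall's lemma shows that $Z^m$ is bounded in $L^p(\Omega\times(0,T);B^\theta_p)$.

By linearity, a subsequence of $Z^m$ converges weakly in $L^p(\Omega\times(0,T)\times\T^d)$ for general data. The stochastic integral in the weak formulation is a bounded linear function of $Z$, hence weakly continuous, and its tail is small by \eqref{tail}. So the limit satisfies the weak formulation for almost every $(\omega,t)$. Choosing continuous versions of its Fourier coefficients gives a solution. Weak limits preserve signs, which proves (b).

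If $Z_0=0$, the limit lies in $L^p(\Omega\times(0,T);B^\theta_p)$. Proposition \ref{Lp} with $m=\infty$ then gives \eqref{Lpest}, and Gronwall's lemma gives \eqref{gron}. Let $X_t$ be any finite partial sum of the series defining $\|Z_t\|^p_{B^{\theta-2/p}_p}$. It is a continuous process. Applying \eqref{Lpest} at the time $T\wedge\inf\{t:X_t\ge r\}$, we get $\PP(\sup_{t\le T}X_t\ge r)\le C/r$, with $C$ independent of the partial sum. Hence $\sup_{t\le T}\|Z_t\|_{B_p^{\theta-2/p}}<\infty$ almost surely. The Fourier coefficients are continuous and the embedding in $C^\beta$ is compact, so (a) follows.

For (c), write the convex set as a countable intersection of half-spaces $\{\ell\cdot u\ge a\}$ and apply (b) to $\ell\cdot Z-a$. The process $tZ_t$ solves \eqref{L} with zero datum and the bounded source $g=Z$. So (a) applies to it for all $p$ and $\theta$.
\end{proof}

\section{Construction of the Solution}\label{construction}

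The aim of this section is the following statement, made precise in Theorem \ref{local}.

\medskip
\emph{For every locally Lipschitz flux and every datum with values in a compact set of states, equation \eqref{SCL} has a unique maximal solution, and this solution has no shocks.}
\medskip

The proof has three steps.
\begin{enumerate}
\item For a globally Lipschitz flux, we deduce stability and uniqueness from the second moment estimate.
\item For such a flux, we construct a global solution. It is the sum of the passively transported datum and a H\"older continuous term that starts from zero.
\item For a general flux, we cut off outside a compact set of states and stop the solution when it reaches the boundary of that set.
\end{enumerate}

\begin{lem}\label{stab}
Let $F$ be Lipschitz on $\R^n$ and let $\tau\le T$ be a stopping time. Suppose that $U$ and $\tilde U$ solve \eqref{L} on $[0,\tau]$ with $g=0$, and with $G=-F(U)$ and $G=-F(\tilde U)+\mathcal R$ respectively. Then
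\[
\E\|U_\tau-\tilde U_\tau\|^2_{H^{-1/2}}+\E\int_0^\tau\|U-\tilde U\|_2^2\,dt\le C\Big(\|U_0-\tilde U_0\|^2_{H^{-1/2}}+\E\int_0^\tau\|\mathcal R\|_2^2\,dt\Big),
\]
where $C$ depends on $T$ and on the Lipschitz constant $L$ of $F$.
\end{lem}

\begin{proof}
The difference $Z=U-\tilde U$ solves \eqref{L} with a flux $G$ satisfying $\|G\|_2\le L|Z|_0+L|\bar Z|+\|\mathcal R\|_2$. Interpolating $|Z|_0$ between $|Z|_{1/4}$ and $|Z|_{-1/2}$, we get
\[
2|Z|_0\|G\|_2\le\tfrac12c_0|Z|_{1/4}^2+C|Z|_*^2+|\bar Z|^2+\|\mathcal R\|_2^2 .
\]
Apply \eqref{L2est} at the times $t\wedge\tau$. The function $t\mapsto\E|Z_{t\wedge\tau}|_*^2$ is bounded by that estimate, and $\bar Z$ is constant. Gronwall's lemma finishes the proof.
\end{proof}

Given $U_0\in L^\infty$, let $V$ denote the solution of \eqref{L} with datum $U_0$, $g=0$ and $G=0$.

\begin{lem}\label{lip}
Let $F$ be Lipschitz on $\R^n$ and $U_0\in L^\infty$. Then \eqref{L} with datum $U_0$, $g=0$ and $G=-F(U)$ has a unique global solution $U$. It is adapted to the filtration of the noise and belongs to $\LL^p$ for all $p<\infty$. Almost surely,
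\[
U-V\in C([0,\infty);C^\beta)\qquad\text{for every }\beta<1 .
\]
\end{lem}

\begin{proof}
Uniqueness is contained in Lemma \ref{stab}. For existence, work in the augmented filtration of the noise and fix $p\ge4$. For $Y\in\LL^p$, let $Z[Y]$ solve \eqref{L} with zero datum, $g=0$ and $G=-F(Y)$. By \eqref{gron},
\[
\E\|Z[Y]_t-Z[Y']_t\|_p^p\le C_T\int_0^t\E\|Y_r-Y'_r\|_p^p\,dr,\qquad t\le T .
\]
So Picard iteration gives a fixed point $U\in\LL^p$ of the map $Y\mapsto V+Z[Y]$. By uniqueness it does not depend on $p$. Theorem \ref{linear}(a), with $p$ large and $\theta$ close to $1$, gives the regularity of $U-V=Z[U]$.
\end{proof}

We now state the main result of this section.

\begin{thm}\label{local}
Let $d\ge2$, let $\W$ be regularizing, and let $\mu\ne0$. Let $\OO\subset\R^n$ be open and convex, and let $F:\OO\to\R^{n\times d}$ be locally Lipschitz. Suppose that $U_0$ is measurable with values in a compact subset of $\OO$. Then \eqref{SCL} has a local solution $(U,\tau)$, adapted to the filtration of the noise, with the following properties.
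\begin{itemize}
\item[(i)] Every local solution $(\tilde U,\tilde\tau)$ with datum $U_0$ satisfies $\tilde\tau\le\tau$ and $\tilde U=U$ on $[0,\tilde\tau)$, almost surely.
\item[(ii)] Almost surely, $\tau>0$ and $U\in C((0,\tau);C^\beta(\T^d))$ for every $\beta<1$.
\item[(iii)] Almost surely on $\{\tau<\infty\}$, the set $\{U_t(x):0<t<\tau,\ x\in\T^d\}$ is not contained in any compact subset of $\OO$.
\end{itemize}
\end{thm}

\begin{proof}
Let $K\subset\OO$ be a compact convex set containing the values of $U_0$. Choose compact convex sets $K_m$ with union $\OO$ such that $K\subset\inter K_1$ and $K_m\subset\inter K_{m+1}$. Let $\pi_m$ be the nearest point projection onto $K_m$. The flux $F\circ\pi_m$ is Lipschitz on $\R^n$. Let $U^m$ be the solution given by Lemma \ref{lip} for this flux. By that lemma and Theorem \ref{linear}(c), $U^m\in C((0,\infty);C^\beta)$ for all $\beta<1$. Define the stopping time
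\[
\tau_m=m\wedge\inf\{t>0:U^m_t(\T^d)\not\subset\inter K_m\}.
\]
The process $V$ takes values in $K$, and $\|U^m_t-V_t\|_\infty\to0$ as $t\to0$. Hence $\tau_m>0$. On $[0,\tau_m]$ the process $U^m$ takes values in $K_m$, and so it solves the equation with flux $F$.

Suppose that $\tilde U$ solves the equation with flux $F$ and datum $U_0$ on $[0,\varsigma]$, for a bounded stopping time $\varsigma$, and that it takes values in a compact subset of $\inter K_m$. Lemma \ref{stab} gives $\tilde U=U^m$ on $[0,\varsigma]$, and therefore $\tau_m\ge\varsigma\wedge m$.

Apply this first with $m+1$ in place of $m$, $\tilde U=U^m$ and $\varsigma=\tau_m$. We get $U^m=U^{m+1}$ on $[0,\tau_m]$, and by continuity $\tau_m<\tau_{m+1}$. So $\tau=\lim\tau_m$ and $U=U^m$ on $[0,\tau_m]$ define a local solution, which satisfies (ii). Applying the same observation to an arbitrary local solution, with $m$ large, gives (i). On $\{\tau<\infty\}$ the function $U_{\tau_m}$ takes a value in $\partial K_m$ for all large $m$. This gives (iii).
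\end{proof}

\begin{rem}
Lemma \ref{stab} also gives continuous dependence on the datum, up to any bounded stopping time before which both solutions stay in a given compact set. In the same sense, $U$ is the limit of every family of approximate solutions whose error term $\mathcal R$ in the flux tends to zero in mean square.
\end{rem}

\section{Global Solutions Without Shocks}\label{globalsec}

We call $F$ \emph{symmetrizable} at $U_*\in\OO$ if it is $C^1$ near $U_*$ and there is a symmetric positive definite matrix $A_0$ such that all the matrices $A_0DF_i(U_*)$ are symmetric.

\begin{thm}\label{whp}
Let $\tau$ be the lifetime in Theorem \ref{local}.
\begin{itemize}
\item[(a)] For every compact set $K\subset\OO$ there are $\mu_0$ and $C$ such that, for all $|\mu|\ge\mu_0$ and all measurable $U_0$ with values in $K$,
\[
\PP(\tau<\infty)\le C\mu^{-4}\|U_0-\bar U_0\|_2^2 .
\]
\item[(b)] Let $\mu\ne0$ be arbitrary, and let $F$ be symmetrizable at $U_*$. There are $r>0$ and $C$ such that
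\[
\PP(\tau<\infty)\le C\|U_0-\bar U_0\|_2^2\qquad\text{whenever }\|U_0-U_*\|_\infty\le r .
\]
\end{itemize}
\end{thm}

\begin{proof}
We change time so that the intensity is $1$ and the flux is $\mu^{-2}F$.

In case (a) we may assume that $K$ is convex. We choose $r>0$ so that the closed $r$-neighbourhood $K^r$ of $K$ lies in $\OO$.

In case (b), the change of unknown $U\mapsto A_0^{1/2}U$ allows us to assume that the matrices $A_i=DF_i(U_*)$ are symmetric. We let $K$ be the closed ball of radius $r$ around $U_*$. Here $r$ is so small that $K^r\subset\OO$ and that the map $u\mapsto(F_i(u)-A_iu)_{i\le d}$ has Lipschitz constant at most $c_0\mu^2/4$ on $K^r$.

In both cases let $L$ be the Lipschitz constant of $F$ on $K^r$, and let $\pi$ be the nearest point projection onto $K^r$. Let $U$ be the global solution for the flux $\mu^{-2}F\circ\pi$. Put
\[
Z=U-V,\qquad G=-\mu^{-2}\big(F(\pi U)-F(\bar U_0)\big),\qquad \varsigma=\inf\{t:\|Z_t\|_\infty\ge r\}.
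\]
Both $U$ and $Z$ solve \eqref{L} with $g=0$ and this $G$, and $\bar Z=0$. Since $V$ takes values in $K$, the process $U$ takes values in $K^r$ up to time $\varsigma$. By Theorem \ref{local}(i) it suffices to estimate $\PP(\varsigma<\infty)$. Fix $T$ and put $\varsigma'=\varsigma\wedge T$. No constant below depends on $T$.

For $t\le\varsigma$ we have $|G|\le\mu^{-2}L|U-\bar U_0|$, and we claim that
\[
(U,\dv G)_*\le\tfrac14c_0|U|_0^2 .
\]
In case (a) this holds once $\mu^2\ge4L/c_0$. In case (b) it follows from the choice of $r$, because $(U,A_i\partial_iU)_*=0$ for a real symmetric matrix $A_i$. Applying \eqref{L2est} to $U$ therefore gives
\[
\E\int_0^{\varsigma'}|U|_0^2\,dt\le\frac2{c_0}|U_0|_0^2,\qquad \E\int_0^{\varsigma'}\|G\|_2^2\,dt\le\frac{2L^2}{c_0\mu^4}|U_0|_0^2 .
\]
Applying \eqref{L2est} to $Z$ gives
\[
\E\int_0^{\varsigma'}\|Z\|_2^2\,dt\le\frac4{c_0^2}\,\E\int_0^{\varsigma'}\|G\|_2^2\,dt .
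\]

Now fix $\theta=\frac34$ and $p=2(d+2)$, so that $B_p^{\theta-2/p}$ embeds in $L^\infty$. Up to time $\varsigma$ we have $|Z|\le r$ and $|G|\le\mu^{-2}L\operatorname{diam}K^r$. In case (a) the last bound is uniform in $|\mu|\ge\mu_0$. By \eqref{Lpest},
\begin{align*}
r^p\,\PP(\varsigma\le T)\le\E\|Z_{\varsigma'}\|_\infty^p&\le C\,\E\int_0^{\varsigma'}\big(\|Z\|_p^p+\|G\|_p^p\big)\,dt\\
&\le C\,\E\int_0^{\varsigma'}\big(\|Z\|_2^2+\|G\|_2^2\big)\,dt\le C\mu^{-4}|U_0|_0^2 .
\end{align*}
Let $T\to\infty$.
\end{proof}

In the presence of an invariant region, no condition on the size of the noise or of the datum is needed. The region may be unbounded.

\begin{thm}\label{global}
Let $\KK\subset\R^n$ be closed and convex, and let $F:\KK\to\R^{n\times d}$ be Lipschitz. Suppose that, for some $a>0$,
\begin{equation}\label{LF}
\mathcal M_i(u,v):=\frac{u+v}2+\frac{F_i(u)-F_i(v)}{2a}\in\KK\qquad\text{for all }u,v\in\KK,\ i\le d .
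\end{equation}
Then, for every $\mu\ne0$ and every bounded measurable $U_0$ with values in $\KK$, equation \eqref{SCL} has a global solution with values in $\KK$. It is unique among the $\KK$-valued solutions in $\LL^2$. Almost surely $U\in C((0,\infty);C^\beta)$ for every $\beta<1$.
\end{thm}

\begin{proof}
The time change replaces $a$ by $a/\mu^2$, so we may take $\mu=1$. Extend $F$ to $\R^n$ by composing it with the nearest point projection onto $\KK$, and let $U$ be given by Lemma \ref{lip}. We only have to show that $U$ takes values in $\KK$.

For $h>0$ put $\nu=da/h$ and
\[
\mathcal M(Y)(x)=\frac1d\sum_{i=1}^d\mathcal M_i\big(Y(x-he_i),Y(x+he_i)\big).
\]
The map $\mathcal M$ is Lipschitz on $L^4$ and preserves $\KK$-valued functions. For $Y\in\LL^4$ define $Y'$ by requiring that $e^{\nu t}Y'$ solve \eqref{L} with datum $U_0$, $G=0$ and $g=\nu e^{\nu t}\mathcal M(Y)$.

Suppose that $Y$ is $\KK$-valued and that $\ell\cdot u\ge b$ on $\KK$. Then $e^{\nu t}(\ell\cdot Y'-b)$ solves \eqref{L} with nonnegative datum and nonnegative source. By Theorem \ref{linear}(b) it is nonnegative. Hence $Y'$ is $\KK$-valued. By \eqref{gron}, the Picard iterates of $Y\mapsto Y'$ starting from $V$ converge in $\LL^4$. Their limit $U^h$ is $\KK$-valued and solves \eqref{L} with $G=0$ and $g=\nu(\mathcal M(U^h)-U^h)$.

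Differentiation shows that $\nu(\mathcal M(Y)-Y)=\dv\mathcal G^h(Y)$, where
\[
\mathcal G^h_i(Y)(x)=\frac1{2h}\int_{-h}^h\Big(-F_i\big(Y(x+ye_i)\big)+a\operatorname{sgn}(y)\,Y(x+ye_i)\Big)dy .
\]
The maps $\mathcal G^h$ are Lipschitz on $L^4$ uniformly in $h$. By continuity of translations, $\mathcal G^h(Y)\to-F(Y)$ in $L^4$ for each $Y\in L^4$. Applying \eqref{gron} to $U^h-U$, we get for $t\le T$
\[
\E\|U^h_t-U_t\|_4^4\le C\int_0^t\E\|U^h_r-U_r\|_4^4\,dr+C\,\E\int_0^T\|\mathcal G^h(U)+F(U)\|_4^4\,dr .
\]
The last term tends to zero by dominated convergence. Hence $U^h\to U$ in $\LL^4$, and $U$ is $\KK$-valued.
\end{proof}

We turn to gas dynamics. The Euler equations of a polytropic gas with exponent $\gamma>1$, density $\rho$, velocity $v$ and pressure $\pr$ are the system \eqref{CL} with
\[
U=(\rho,\rho v,\mathcal E),\qquad F(U)=\big(\rho v,\ \rho v\otimes v+\pr I,\ (\mathcal E+\pr)v\big),\qquad \mathcal E=\frac{\rho|v|^2}2+\frac{\pr}{\gamma-1}.
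\]

\begin{cor}\label{euler}
Let $d\ge2$ and $\mu\ne0$. Let $\rho_0>0$, $\pr_0>0$ and $v_0$ be measurable, and suppose that $\rho_0$, $1/\rho_0$, $\pr_0$, $1/\pr_0$ and $|v_0|$ are bounded by $B$. Then the Euler equations perturbed as in \eqref{SCL} have a unique maximal solution. It conserves mass, momentum and energy, and it is H\"older continuous in space, of every order less than one, for $0<t<\tau$. Almost surely on $\{\tau<\infty\}$,
\[
\sup_{t<\tau}\big\|\rho+\rho^{-1}+\pr+\pr^{-1}+|v|\big\|_\infty=\infty .
\]
We have $\PP(\tau<\infty)\le C_B\mu^{-4}$ for $|\mu|\ge\mu_B$. For each $\mu\ne0$, the probability $\PP(\tau<\infty)$ tends to zero as the datum tends uniformly to a constant state with positive density and pressure.
\end{cor}

\begin{proof}
The pressure is a concave function of $U$ on $\{\rho>0\}$, so $\OO=\{\rho>0,\ \pr>0\}$ is convex. The flux is smooth on $\OO$. The Hessian of the entropy $-\rho\log(\pr\rho^{-\gamma})$ is positive definite and symmetrizes the system \cite{Daf}. Apply Theorems \ref{local} and \ref{whp}.
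\end{proof}

The same argument applies to the isentropic equations.

For a relativistic polytropic gas with $1<\gamma<2$, in units in which the speed of light is $1$, put $\Gamma=(1-|v|^2)^{-1/2}$ and $w=\rho+\frac{\gamma}{\gamma-1}\pr$. The unknown and the flux are
\begin{equation}\label{rel}
\begin{gathered}
U=(D,S,E)=(\rho\Gamma,\ w\Gamma^2v,\ w\Gamma^2-\pr),\\
F(U)=(Dv,\ S\otimes v+\pr I,\ S).
\end{gathered}
\end{equation}
The states with $\rho>0$, $\pr>0$, $|v|<1$ correspond bijectively to the interior of the convex cone
\[
\KK_{\rm rel}=\big\{D\ge0,\ E\ge(D^2+|S|^2)^{1/2}\big\};
\]
see Wu and Tang \cite{WT}. The boundary of this cone contains the vacuum.

\begin{cor}\label{relativistic}
Let $d\ge2$ and $\mu\ne0$. The conclusions of Theorem \ref{global} hold for
\begin{itemize}
\item[(a)] every system whose flux is Lipschitz on $\KK=\R^n$;
\item[(b)] every scalar law with locally Lipschitz flux, with $\KK$ any compact interval;
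\item[(c)] the relativistic Euler equations \eqref{rel}, with $\KK=\KK_{\rm rel}$.
\end{itemize}
\end{cor}

\begin{proof}
In (a), condition \eqref{LF} is void. In (b), take $a$ larger than the Lipschitz constant of $F$ on $\KK$. Then $\mathcal M_i$ is nondecreasing in both arguments and $\mathcal M_i(u,u)=u$, which gives \eqref{LF}. In (c), the hypotheses hold with $a=1$ by Lemma \ref{relflux} and convexity.
\end{proof}

\begin{rem}
For a fixed exponent $\beta<1$, the proofs use only finitely many pairs $(p,\theta)$, and they use \eqref{H} only through the smallness of $\limsup\varpi$. For a single Kraichnan field, $\limsup\varpi\le C\alpha$. Hence all the results hold, with that exponent $\beta$, for the classical Kraichnan noise $\W^\alpha$ with $0<\alpha\le\alpha_0(d,\beta)$.
\end{rem}

\begin{rem}
The conservation of the integrals $\int\Psi(U)\,dx$ by the noise is only formal, and one cannot expect a full derivative. Let $F=0$ and let $U_0$ be nonconstant. Then \eqref{L2est} gives $\int_0^\infty\E|U_t|_0^2\,dt<\infty$. If $U$ belonged to $L^2(\Omega\times(0,T);H^1)$ for all $T$, summing \eqref{master} over $\xi$ would show that $\E|U_t|_0^2$ is constant, a contradiction. The regularization is thus accompanied by anomalous dissipation.
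\end{rem}

\appendix

\section{Technical Estimates}

\begin{lem}\label{weights}
Let $\mathcal L$ be given by \eqref{rates} for a regularizing noise. There are $R_0\ge1$ and $c>0$ such that the functions $\varphi_a(\xi)=\max(|\xi|,R_0)^{-a}$, $a=1,2$, satisfy $\mathcal L\varphi_a\le-c|\xi|^{3/2}\varphi_a$ on $\Z_0^d$.
\end{lem}

\begin{proof}
Let $f(\xi)=|\xi|^{-a}$ and $r=|\xi|$. We split the sum
\[
\mathcal Lf(\xi)=\sum_{k\ne0,-\xi}c_k^2\,|\Pi_k\xi|^2\big(f(\xi+k)-f(\xi)\big)
\]
into three parts.

For $|k|\le r/2$, pair $k$ with $-k$. The second difference of $f$ is at most $C|k|^2r^{-a-2}$, so this part is at most $Cr^{-a}s(r/2)$.

For $r/2<|k|\le4r$, use $\Pi_k\xi=\Pi_k(\xi+k)$. It gives
\[
|\Pi_k\xi|^2f(\xi+k)\le|\xi+k|^{2-a}\le Cr^{-a}|k|^2,
\]
so this part is at most $Cr^{-a}s(4r)$.

For $|k|>4r$ we have $f(\xi+k)\le f(\xi)/3$. By \eqref{iso}, this part is at most $-\frac43\kappa(4r)r^{2-a}$.

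Altogether $\mathcal Lf(\xi)\le\kappa(4r)r^{2-a}\big(-\frac43+C\varpi(4r)\big)$. By \eqref{H} there is $R_0\geq1$ such that $\mathcal Lf(\xi)\le-\kappa(4r)r^2f(\xi)$ for $r>R_0$. At such points $\varphi_a$ touches $f$ from below, so it satisfies the same inequality.

If $r\le R_0$, then $\varphi_a$ is maximal at $\xi$ and every term of $\mathcal L\varphi_a(\xi)$ is nonpositive. Keeping only those with $|k|>4R_0$, we get $\mathcal L\varphi_a(\xi)\le-\frac43\kappa(4R_0)r^2\varphi_a(\xi)$. The lemma follows from \eqref{slow} with $\varepsilon=\frac12$.
\end{proof}

The next inequality is known; see \cite[Chapter 2]{BCD}. We include the short proof.

\begin{lem}\label{bernstein}
Let $2\le p<\infty$, and let $f$ be real with spectrum in $\{N/2\le|\xi|\le2N\}$. Then
\[
\int_{\T^d}|f|^{p-2}|\nabla f|^2\,dx\ge c_pN^2\|f\|_p^p .
\]
\end{lem}

\begin{proof}
We have $f=\dv Y$ with $Y=\nabla\Delta^{-1}f$ and $\|Y\|_p\le CN^{-1}\|f\|_p$. Integration by parts and H\"older's inequality give
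\[
\|f\|_p^p=-(p-1)\int|f|^{p-2}\,Y\cdot\nabla f\le CN^{-1}\|f\|_p^{p/2}\Big(\int|f|^{p-2}|\nabla f|^2\Big)^{1/2}.\qedhere
\]
\end{proof}

The second assertion of the last lemma is due to Wu and Tang \cite{WT}.

\begin{lem}\label{relflux}
For $1<\gamma<2$, the flux \eqref{rel} extends to a Lipschitz map on $\KK_{\rm rel}$. Moreover $U\pm F_i(U)\in\KK_{\rm rel}$ for all $U\in\KK_{\rm rel}$.
\end{lem}

\begin{proof}
Let $U$ be an interior point and put $H=E+\pr=w\Gamma^2$, so that $v=S/H$. The pressure is determined by the equation
\[
\Phi(\pr,D,S,E):=\frac{|S|^2}{E+\pr}+D\Big(1-\frac{|S|^2}{(E+\pr)^2}\Big)^{1/2}+\frac{\pr}{\gamma-1}-E=0 .
\]
Using $D\Gamma/H=\rho/w\in(0,1)$, we find
\[
\partial_\pr\Phi=\frac1{\gamma-1}-|v|^2\Big(1-\frac\rho w\Big)\ge\frac{2-\gamma}{\gamma-1},
\]
as well as $|\partial_D\Phi|\le1$, $|\nabla_S\Phi|\le2$ and $|\partial_E\Phi|\le2$. By the implicit function theorem, $|\nabla_U\pr|\le C$ and hence $|\nabla_Uv|\le C/H$. Since $D\le H$ and $|S|\le H$, the derivative of $F$ is bounded on the convex interior of $\KK_{\rm rel}$. This proves the first assertion.

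For $|b|\le1$ put $\ell=\Gamma(1+bv_i)>0$. Then
\[
U+bF_i(U)=\big(\rho\ell,\ w\Gamma\ell\,v+b\pr e_i,\ w\Gamma\ell-\pr\big)=:(D',S',E').
\]
Since $w-2\pr>\rho$,
\[
E'^2-|S'|^2=\ell^2w(w-2\pr)+(1-b^2)\pr^2>\rho^2\ell^2=D'^2 .
\]
In particular $E'$ does not vanish for $|b|\le1$, and it is positive for $b=0$. So $U+bF_i(U)\in\KK_{\rm rel}$. Boundary points follow by continuity.
\end{proof}

\end{document}
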